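\documentclass[12pt]{amsart}

\title{Trees of Type III Factors and Tarski's Cube Problem for Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ot}{\mathbin{\bar\otimes}}

\begin{document}
\maketitle

\section{Introduction}

In \cite{oz}, Ozawa showed that a tracial free product of semiexact non-prime non-injective $\text{II}_1$ factors remembers its free factors. Asher \cite{as} replaced the traces by arbitrary states, which takes the free product into type III, and deduced that the free powers of such a factor are pairwise non-isomorphic. Other tracial classes were treated in \cite{ipp} and \cite{pe}. Houdayer and Ueda \cite{hu} then proved the uniqueness theorem for a large class of non-injective factors of arbitrary type, including all the non-prime and the non-full ones.

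These theorems compare two decompositions whose free factors all come from a rigid class. Some hypothesis is unavoidable, since the free group factors are isomorphic \cite{oa}. For groups, however, Kurosh's theorem describes \emph{every} free product decomposition. One would like to list all decompositions of a type III factor in the same way, and to know which relations can hold among them.

In this paper we will do this for iterated free products in which the state is allowed to change from one step to the next. Such a construction is described by a tree, with factors at half of the vertices and states at the others. We prove that when the factors are non-prime and non-injective, the resulting algebra remembers the tree (Theorem 4.1). When the states are ergodic, we obtain a complete classification up to isomorphism, and we show that every free product decomposition, into any algebras and for any states, comes from cutting the tree at a vertex (Theorem 4.2). The earlier uniqueness theorems for non-prime factors concern trees with a single state vertex.

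Our main application is that every conceivable addition table occurs. \emph{For each countable commutative semigroup $S$ there are pairwise non-isomorphic full $\text{III}_1$ factors $M_s$, $s \in S$, such that $M_s$ is a free product of $M_{t_1},\dots,M_{t_n}$, for some choice of states, if and only if $s = t_1+\dots+t_n$} (Corollary 5.4). This is the analogue for free products of Ketonen's theorem on countable Boolean algebras \cite{ke}. In particular there is a factor which is a free product of three copies of itself but not of two, which answers the free product form of Tarski's cube problem. There are also two non-isomorphic factors each of which is a free factor of the other. In contrast with the conclusion of \cite{as}, the isomorphism relation among the free powers of a single factor can be any equivalence relation on the positive integers (Corollary 5.5).

To locate the rigid pieces we follow the scheme of \cite{oz} and \cite{as}, and the one deep input there is a theorem from \cite{hu}. The tree is recovered by comparing corners of states, a relation studied by Houdayer, Shlyakhtenko and Vaes \cite{hsv}. We control it by the elementary spectral argument that is used in \cite{ue2} to compute centralizers of free product states.

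\section{Tree Products}

Throughout, von Neumann algebras have separable predual, and states and conditional expectations are faithful and normal. A \emph{functional} is a nonzero positive normal functional, not necessarily faithful. A state is \emph{ergodic} if its centralizer is $\C$. An algebra other than $\C$ with an ergodic state is a $\text{III}_1$ factor, see \cite{mv}. We refer to \cite{ta} for modular theory and to \cite{vo} for reduced free products.

A \emph{tree of factors} is a countable tree $T$ with at least one edge, in which each edge joins a \emph{factor vertex} $p$ to a \emph{state vertex} $v$, together with a factor $P_p$ for each $p$ and a state $\varphi_{p,v}$ on $P_p$ for each edge. We require each factor vertex to have finitely many neighbors. The \emph{branches} at $v$ are the components of $T \setminus \{v\}$.

A \emph{tree product} of $T$ is a von Neumann algebra $M$ generated by unital copies of the $P_p$, with conditional expectations $E_p : M \to P_p$, such that for every state vertex $v$:
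\begin{enumerate}
\item[(i)] the state $\varphi_v = \varphi_{p,v} \circ E_p$ is the same for all neighbors $p$ of $v$;
\item[(ii)] the algebras generated by the different branches at $v$ are free with respect to $\varphi_v$.
\end{enumerate}
A nonempty set $S$ of factor vertices is \emph{connected} if $S$ and its neighbors span a subtree $T_S$. We write $M_S$ for the algebra generated by the $P_p$, $p \in S$.

\begin{lem}
Every tree of factors has a tree product, unique up to an isomorphism which is the identity on each $P_p$ and preserves each $\varphi_v$. If $S$ is connected, then $M_S$ is the tree product of $T_S$, and there is a conditional expectation $E_S : M \to M_S$ preserving $\varphi_v$ for all $v \in T_S$.
\end{lem}

Proof: We begin with the last sentence. If $v,v'$ are neighbors of $p$, then $[D\varphi_v : D\varphi_{v'}]_t \in P_p$. By the chain rule this cocycle lies in $M_S$ for all $v,v' \in T_S$. As $\sigma^{\varphi_{v'}}$ preserves the factors adjacent to $v'$, it follows that $\sigma^{\varphi_v}$ preserves $M_S$. Let $E_S$ be the $\varphi_v$-preserving expectation. If $p \in S$ is adjacent to $v$, then $E_p E_S = E_p$, so $E_S$ preserves $\varphi_{v'}$ for every neighbor $v'$ of $p$. Continuing along paths, it preserves all the states of $T_S$. Conditions (i) and (ii) clearly pass to $M_S$.

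Now suppose that $S$ is finite and that $p \notin S$ is adjacent to $v \in T_S$. By (ii),
$$(M_{S \cup \{p\}},\varphi_v) = (M_S,\varphi_v) * (P_p,\varphi_{p,v}),$$
and $E_S$, $E_p$ restrict to the canonical expectations of this free product. Uniqueness follows by induction on $S$.

For existence, take this formula as the definition of $M_{S \cup \{p\}}$, and extend the old expectations by composing with the one onto $M_S$. Only (ii) at a state vertex $u \ne v$ of $T_S$ needs proof. Write $(M_S,\varphi_u) = N_1 * N_2$, where $N_1$ is generated by the branch at $u$ containing $v$ and $N_2$ by the others. We must show that $N_1 \vee P_p$ is free from $N_2$ for $\varphi_u$. The centered part of $N_1 \vee P_p$ is densely spanned by the centered elements of $N_1$ and by the words $x_0 y_1 x_1 \cdots y_k x_k$, with $k \ge 1$, $x_i \in N_1$, $y_i \in P_p$, and $y_1,x_1,\dots,x_{k-1},y_k$ centered for $\varphi_v$. Form an alternating product of such elements with centered elements of $N_2$. If no $y_i$ occurs, it is a reduced word in $N_1 * N_2$. Otherwise, each element of $M_S$ standing between two consecutive letters from $P_p$ is either an inner $x_i$ or lies in the kernel of the expectation onto $N_1$. In both cases it is centered for $\varphi_v$, so the expectation onto $M_S$ annihilates the product. Thus $\varphi_u$ vanishes on the product in all cases.

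If $T$ is infinite, exhaust it by finite connected sets and take the inductive limit with respect to a fixed $\varphi_v$. The expectations extend to the limit, and (i) and (ii) persist. $\square$

\medskip

By uniqueness, gluing two trees at a state vertex corresponds to taking the free product with respect to the states at that vertex. We will also use the following chain. Let $v_1,\dots,v_d$ be the neighbors of $p$, and let $O_j$ be generated by the branches at $v_j$ that do not contain $p$. Put $N_0 = P_p$ and $N_j = N_{j-1} \vee O_j$. Then $N_d = M$ and
\begin{equation}\label{chain}
(N_j,\varphi_{v_j}) = (N_{j-1},\varphi_{v_j}) * (O_j,\varphi_{v_j}).
\end{equation}

\begin{lem}
The tree product is unchanged, up to isomorphism, if each $\varphi_{p,v}$ is replaced by $\varphi_{p,v}(u_{p,v}^* \cdot u_{p,v})$ for a unitary $u_{p,v} \in P_p$.
\end{lem}

Proof: Since $T$ is a tree, we can choose unitaries $w_p, w_v \in M$ with $w_v = w_p u_{p,v}$ on every edge. Embed $P_p$ in $M$ by $\operatorname{Ad} w_p$, and conjugate $E_p$ accordingly. Then (i) holds for the new states, with $\varphi_v(w_v^* \cdot w_v)$ in place of $\varphi_v$. The unitary $w_v^* w_q$ is a product of unitaries from the factors on the path from $v$ to $q$. By induction on the distance from $v$, the conjugates $w_v^* w_q P_q w_q^* w_v$, for $q$ in a given branch at $v$, generate the same algebra as the $P_q$ do. So the new branch algebras at $v$ are the conjugates of the old ones by $w_v$. They are therefore free and generate $M$. $\square$

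\section{Intertwining of States and Subalgebras}

Let $(M,\varphi) = (N_1,\varphi_1) * (N_2,\varphi_2)$ and $H_i^0 = L^2(N_i) \ominus \C$. Grouping the reduced words gives two decompositions
\begin{align}
L^2(M) &= L^2(N_1) \oplus \left( L^2(N_1) \otimes K_1 \otimes L^2(N_1) \right), \label{d1}\\
L^2(M) &= L^2(N_1) \otimes K_2 \otimes L^2(N_2). \label{d2}
\end{align}
Here $K_1$ is the sum of the alternating tensor products that begin and end with $H_2^0$, and $K_2$ is the sum of $\C$ and those that begin with $H_2^0$ and end with $H_1^0$. The left action of $N_1$ is on the first leg, the right action of $N_1$ (respectively $N_2$) is on the last leg, and $\Delta_\varphi^{it}$ acts leg by leg.

For functionals $\omega,\omega'$ on any von Neumann algebra $M$, let $\sigma^{\omega,\omega'}$ be the relative modular flow on $s(\omega) M s(\omega')$. Thus $\Delta_{\omega,\omega'}^{it}\, x \xi_{\omega'} = \sigma^{\omega,\omega'}_t(x) \xi_{\omega'}$. A \emph{link} between $\omega$ and $\omega'$ is a nonzero $x$ with $\sigma_t^{\omega,\omega'}(x) = \lambda^{it} x$ for some $\lambda > 0$. By averaging, a link exists if and only if $\Delta_{\omega,\omega'}^{it}$ has an eigenvector in $s(\omega)L^2(M)s(\omega')$. Adjoints and nonzero products of links are links. A partial isometry $w$ with $ww^* = s(\omega)$ links $\omega$ to $\omega(w \cdot w^*)$.

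If $x$ links two ergodic states, then $xx^*$ and $x^*x$ are scalars. So $x$ is a multiple of a unitary that conjugates one state to the other, and $\lambda = 1$. In particular the modular operator of an ergodic state has no eigenvector orthogonal to the cyclic vector.

Given an expectation $E_N : M \to N$, we say that $\omega$ \emph{comes from} $N$ if $\omega = \omega \circ E_N$. The links in $N$ between two such functionals are exactly the links between their restrictions.

\begin{lem}
Let $(M,\varphi) = (N_1,\varphi_1) * (N_2,\varphi_2)$, and let $x$ link a functional $\omega$ coming from $N_1$ to a functional $\omega'$ coming from $N_j$. Suppose that $j = 2$, or that $j = 1$ and $x \notin N_1$. Then $\omega$ is linked to $\varphi$ by an element of $N_1$, and $\omega'$ is linked to $\varphi$ by an element of $N_j$. If $j = 1$, then $\varphi_2$ is not ergodic.
\end{lem}

Proof: The cocycles of $\omega$ and $\omega'$ with respect to $\varphi$ lie in $N_1$ and $N_j$. So on $L^2(N_1) \otimes K_j \otimes L^2(N_j)$ we have
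$$\Delta_{\omega,\omega'}^{it} = \Delta_{\omega,\varphi_1}^{it} \otimes \Delta_\varphi^{it}|_{K_j} \otimes \Delta_{\varphi_j,\omega'}^{it}.$$
By hypothesis the eigenvector $x\xi_{\omega'}$ has a nonzero component in this space. A tensor product of one-parameter unitary groups has an eigenvector only if each factor does, since a convolution with a continuous measure is continuous. This gives the two links. Finally, every summand of $K_1$ has $H_2^0$ as a tensor factor. $\square$

\medskip

We call a tree of factors \emph{reduced} if every state vertex has at least two neighbors and, for each $p$, no two of the states $\varphi_{p,v}$ are linked.

\begin{lem}
Let $M$ be the tree product of a reduced tree, and let $\omega$ come from $P_p$.
\begin{enumerate}
\item[(a)] If $\omega$ is linked to $\varphi_v$ for a neighbor $v$ of $p$, then there is such a link in $P_p$.
\item[(b)] The states $\varphi_v$ and $\varphi_{v'}$ are not linked for $v \ne v'$.
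\item[(c)] If $\omega$ is linked to a functional $\omega'$ coming from $P_q$, with $q \ne p$, then $p$ and $q$ have a common neighbor $v$, and $\omega$ is linked to $\varphi_v$ by an element of $P_p$.
\item[(d)] If all the $\varphi_{p,v}$ are ergodic, then so are all the $\varphi_v$.
\end{enumerate}
\end{lem}

Proof: (a) Use the chain \eqref{chain}. We show by induction on $j$, for all $\omega$ and $k$, that a link in $N_j$ between $\omega$ and $\varphi_{v_k}$ yields one in $P_p$. Suppose that the link is not in $N_{j-1}$. By Lemma 3.1, both $\omega$ and $\varphi_{v_k}$ are linked to $\varphi_{v_j}$ in $N_{j-1}$, and hence in $P_p$. As the tree is reduced, $k = j$, and we are done.

(b) Let $v,p,u$ be the first three vertices on the path from $v$ to $v'$. If $\varphi_v$ is linked to $\varphi_{v'}$, then it is linked to $\varphi_u$. Indeed, either $u = v'$, or the two states come from different branches at $u$ and Lemma 3.1 applies. By (a) this contradicts reducedness.

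(c) Let $v$ and $v'$ be the first and last state vertices on the path from $p$ to $q$. Lemma 3.1, applied at $v$, shows that $\omega$ and $\omega'$ are both linked to $\varphi_v$. Now $\varphi_v$ comes from $P_p$, so applying the lemma at $v'$ to $\varphi_v$ and $\omega'$ shows that $\varphi_v$ is linked to $\varphi_{v'}$. Hence $v = v'$ by (b), and (a) gives the last claim.

(d) For finite connected $S$ we use induction. Each state of $M_{S \cup \{p\}} = M_S * P_p$ comes from one of the two free factors and is ergodic there. By the last sentence of Lemma 3.1, its centralizer lies in that free factor. In general, $E_S$ maps the centralizer of $\varphi_v$ into that of its restriction, and $E_S \to \mathrm{id}$ as $S$ increases. $\square$

\medskip

We turn to subalgebras. Call an $N_1$-$N_2$ bimodule \emph{coarse} if the two actions extend to a normal representation of $N_1 \ot N_2^{op}$. In a free product, $L^2(M) \ominus L^2(N_1)$ is coarse over $N_1$ by \eqref{d1}, and $L^2(M)$ is a coarse $N_1$-$N_2$ bimodule by \eqref{d2}. So in a tree product $L^2(M) \ominus L^2(P_p)$ is coarse over $P_p$, by \eqref{chain}, and $L^2(M)$ is a coarse $P_p$-$P_q$ bimodule for $p \ne q$.

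Every diffuse algebra contains a diffuse abelian subalgebra with expectation (\cite{hu2}, Lemma 2.1). The next lemma is a variant of Lemma 2.3 in \cite{as}.

\begin{lem}
Let $N_1,N_2 \subseteq M$ be with expectation, let $A \subseteq fN_2f$ be diffuse abelian with expectation, and let $\theta : A \to N_1$ be a normal $*$-homomorphism. Suppose that $x \in Mf$ satisfies $\theta(a)x = xa$ for all $a \in A$. If $L^2(M)$ is a coarse $N_1$-$N_2$ bimodule, then $x = 0$. If $N_1 = N_2 = N$ and $L^2(M) \ominus L^2(N)$ is coarse, then $x \in N$.
\end{lem}

Proof: Choose a functional on $N_2$ with support $f$ that centralizes $A$, and let $\xi \in L^2(N_2)$ be its vector. Then $\eta = x\xi$ satisfies $\eta = \sum_k \theta(a_k) \eta a_k$ for every finite partition $(a_k)$ of $f$ in $A$. As the mesh tends to zero, $\sum_k \theta(a_k) \otimes a_k^{op} \to 0$ strongly in $N_1 \ot N_2^{op}$. So $\eta$ has no component in a coarse sub-bimodule. This gives $x\xi = 0$ in the first case and $(x - E_N(x))\xi = 0$ in the second. $\square$

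\medskip

Let $Q$ be a diffuse factor with expectation in a corner of $M$. We write $Q \prec N$ if there is a nonzero partial isometry $w \in M$ with $ww^* \in Q$ and $w^*Qw \subseteq N$. Multiplying $w$ on the left by a partial isometry of $Q$, we may replace $ww^*$ by any nonzero projection of $Q$ subequivalent to it. Two remarks will be used repeatedly.

First, if $L^2(M)$ is a coarse $N_1$-$N_2$ bimodule, then we cannot have both $Q \prec N_1$ and $Q \prec N_2$. Otherwise we could arrange that $w_1w_1^* = w_2w_2^*$, and $w_1^*w_2$ would contradict Lemma 3.3.

Second, suppose that $Q$ is irreducible, that $w^*Qw \subseteq N$ as above, and that $\omega$ comes from $Q$ with $s(\omega) \le ww^*$. Then
\begin{equation}\label{transport}
\omega(w \cdot w^*) \text{ comes from } N.
\end{equation}
Indeed, $F = w^*E_Q(w \cdot w^*)w$ and $F \circ E_N$ are both expectations of $w^*wMw^*w$ onto the irreducible subalgebra $w^*Qw$. They therefore agree, by Th\'eor\`eme 1.5.5 of \cite{co}.

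Call $Q$ \emph{malnormal} if $A' \cap eMe \subseteq Q$ whenever $e \in Q$ is a projection and $A \subseteq eQe$ is diffuse abelian with expectation. This implies irreducibility, and it passes to corners and conjugates of $Q$. By Lemma 3.3, each $P_p$ is malnormal in a tree product. Recall that a factor is \emph{non-prime} if it is a tensor product of two diffuse factors. We need the following case of Theorem 4.4 of \cite{hu}.

\begin{thm}[Houdayer--Ueda]
Let $M$ be the reduced free product of an arbitrary family $(N_i,\varphi_i)$, and let $A \subseteq 1_A M 1_A$ be a finite subalgebra with expectation such that $A' \cap 1_A M 1_A$ is non-injective. Then there are an index $i$, projections $e \in A$ and $f \in N_i$, a nonzero partial isometry $v \in eMf$, and a unital normal $*$-homomorphism $\theta : eAe \to fN_if$ whose range is with expectation, such that $av = v\theta(a)$ for all $a \in eAe$.
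\end{thm}

\begin{lem}
Let $Q$ be a malnormal non-prime non-injective factor in a corner of such a free product. Then $Q \prec N_i$ for some $i$, and $w$ can be chosen so that $w^*Qw$ is again non-prime.
\end{lem}

Proof: Write $Q = Q_1 \ot Q_2$ with both factors diffuse and $Q_2$ non-injective. Let $A \subseteq Q_1$ be diffuse abelian with expectation, and put $D = A' \cap Q_1$. The relative commutant of $A$ is $D \ot Q_2$, so Theorem 3.4 gives $i$, $e$, $\theta$ and $v$. By malnormality $r = vv^* \in D \ot Q_2$. The elements of $v^*(D \ot Q_2)v$ commute with $\theta(Ae)$, so they lie in $N_i$ by Lemma 3.3.

There are nonzero projections $a_1 \in D$ and $a_2 \in Q_2$ such that $a_1 \otimes a_2$ is subequivalent to $r$ in $D \ot Q_2$. Indeed, if $r$ is infinite, it dominates a properly infinite projection, which is equivalent to its central support. If $r$ is finite, then $Q_2$ is of type II, and comparison of center-valued traces lets us take $a_1$ finite and $a_2$ of small trace.

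Choose $c \in D \ot Q_2$ with $cc^* = a_1 \otimes a_2$ and $c^*c \le r$, and put $w = cv$. Then $w^*(a_1 \otimes a_2Q_2a_2)w \subseteq N_i$. This algebra contains a diffuse abelian subalgebra with expectation, and it commutes with $w^*(a_1Q_1a_1 \otimes a_2)w$. By Lemma 3.3 the latter also lies in $N_i$. Hence $w^*Qw \subseteq N_i$. $\square$

\begin{prop}
Let $M$ be a tree product, and let $Q \subseteq M$ be a malnormal non-prime non-injective subfactor. Then $Q \prec P_p$ for some $p$.
\end{prop}

Proof: By Lemma 3.5 and the first remark above, each state vertex $v$ has a unique neighbor $\pi(v)$ such that $Q$ embeds, in the sense of $\prec$, into the branch at $v$ containing $\pi(v)$. We claim that some $p$ satisfies $\pi(v) = p$ for all its neighbors $v$.

If not, there is a ray $p_0,v_1,p_1,v_2,\dots$ in $T$ with $\pi(v_n) = p_n$. Let $C_n$ be generated by the branches at $v_n$ that do not contain $p_n$. These algebras increase and generate $M$, so their $\varphi_{v_1}$-preserving expectations $E_n$ converge strongly to the identity. A corner of $Q$ is conjugate into the algebra of the remaining branch, which is free from $C_n$. Since $Q$ is a factor, $L^2(M)$ is a coarse $C_n$-$Q$ bimodule. Therefore, for $x_k,y_k \in Q$,
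$$\Big\| \sum_k x_k J y_k^* J \Big\| \le \liminf_n \Big\| \sum_k E_n(x_k) J y_k^* J \Big\| \le \Big\| \sum_k x_k \otimes y_k^{op} \Big\|_{min}.$$
Restricting to $L^2(Q)$ shows that $Q$ is semidiscrete, hence injective. This contradiction proves the claim.

For this $p$, descend the chain \eqref{chain}. If a non-prime corner of $Q$ has been conjugated into $N_j$, then Lemma 3.5 conjugates a smaller one into $N_{j-1}$ or into $O_j$. The second case is excluded because $\pi(v_j) = p$. After $d$ steps we reach $P_p$. $\square$

\section{Kurosh-Type Theorem}

\begin{thm}
Let $T$ and $T'$ be reduced trees of non-prime non-injective factors, with tree products $M$ and $M'$. If $M \simeq M'$, then there is a tree isomorphism $\alpha : T \to T'$, preserving the two kinds of vertices, such that $P_p$ is stably isomorphic to $P'_{\alpha(p)}$ for all $p$.

Suppose moreover that all the states in both trees are ergodic. Then $M \simeq M'$ if and only if there are such an $\alpha$ and isomorphisms $\theta_p : P_p \to P'_{\alpha(p)}$ for which $\varphi_{p,v} \circ \theta_p^{-1}$ is unitarily conjugate to $\varphi'_{\alpha(p),\alpha(v)}$ on every edge.
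\end{thm}

Proof: Identify $M$ with $M'$. By Proposition 3.6 we have $P_p \prec P'_{\alpha(p)}$, through a partial isometry $w_p$, and $P'_q \prec P_{\beta(q)}$, for certain maps $\alpha$ and $\beta$ between the sets of factor vertices. Let $B = \mathbb{B}(\ell^2)$. In $P_p \ot B$ the projection $w_pw_p^* \otimes 1$ is equivalent to $1$, and so is $w_p^*w_p \otimes 1$ in $P'_{\alpha(p)} \ot B$. Thus there are unitaries $u_p, u'_q \in M \ot B$ with
$$u_p^*(P_p \ot B)u_p \subseteq P'_{\alpha(p)} \ot B, \qquad u_q'^*(P'_q \ot B)u'_q \subseteq P_{\beta(q)} \ot B.$$
Coarseness survives tensoring with $B$. So Lemma 3.3, applied to the adjoint of $u_pu'_{\alpha(p)}$, shows that $\beta(\alpha(p)) = p$ and that $u_pu'_{\alpha(p)} \in P_p \ot B$. By symmetry $\alpha$ is a bijection, and the displayed inclusions are equalities.

Now let $p \ne q$ have a common neighbor $v$. Every projection is equivalent to one in the centralizer of a given state (\cite{hu}, Lemma 2.1). We may therefore assume that $g = w_pw_p^*$ and $h = w_qw_q^*$ centralize $\varphi_v$. By freeness $\varphi_v(gh) = \varphi_v(g)\varphi_v(h) > 0$, so $gh$ is a link between $\varphi_v(g \cdot g)$ and $\varphi_v(h \cdot h)$. By \eqref{transport}, $w_p^*w_q$ then links a functional coming from $P'_{\alpha(p)}$ to one coming from $P'_{\alpha(q)}$. By Lemma 3.2(c), $\alpha(p)$ and $\alpha(q)$ have a common neighbor. The same holds for $\beta$.

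In a reduced tree, the state vertices correspond to the maximal sets of factor vertices in which any two have a common neighbor. Hence $\alpha$ extends to an isomorphism of trees.

If the states are ergodic, the factors are of type III. We can then omit $B$ and take $w_p$ unitary, with $w_p^*P_pw_p = P'_{\alpha(p)}$. Put $\theta_p = \operatorname{Ad} w_p^*$. The argument above, with $g = h = 1$, and Lemma 3.2(c) show that $\varphi_{p,v} \circ \theta_p^{-1}$ is linked to $\varphi'_{\alpha(p),\alpha(v)}$. Being ergodic, these states are unitarily conjugate. The converse follows from Lemmas 2.1 and 2.2. $\square$

\medskip

In the next theorem nothing is assumed about the free factors or their states.

\begin{thm}
Let $M$ be the tree product of a reduced tree of non-prime non-injective factors with ergodic states. Suppose that $(M,\psi)$ is the reduced free product of two or more algebras $(N_j,\psi_j)$, none equal to $\C$. Then there are a state vertex $v$ and a unitary $u \in M$ such that $\psi(u \cdot u^*) = \varphi_v$ and each $u^*N_ju$ is generated by a set of branches at $v$.
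\end{thm}

Proof: By Lemma 3.2(b) and (d), the state $\psi$ determines $v$, and determines $u$ up to a scalar. So it is enough to treat two free factors $N_1$, $N_2$.

Each $P_p$ is of type III. By Lemma 3.5 there are thus an index $i(p)$ and a partial isometry $w_p$ with $w_pw_p^* = 1$ and $w_p^*P_pw_p \subseteq N_{i(p)}$. Put $f_p = w_p^*w_p$. For a neighbor $v$ of $p$, the functional $\psi_{p,v} = \varphi_v(w_p \cdot w_p^*)$ comes from $N_{i(p)}$ by \eqref{transport}, and it is ergodic on $f_pMf_p$. If $q$ is another neighbor of $v$, then $w_p^*w_q$ links $\psi_{p,v}$ to $\psi_{q,v}$. Call $v$ \emph{exceptional} if it has neighbors $p,q$ such that $i(p) \ne i(q)$ or $w_p^*w_q \notin N_{i(p)}$.

Suppose that no vertex is exceptional. Then $i$ is constant, say equal to $1$, and multiplying along paths gives $w_p^*w_q \in N_1$ for all $p$ and $q$. Hence $w_p^*P_qw_p \subseteq N_1$ for all $q$, and so $f_pMf_p \subseteq N_1$. This is absurd: if $z \in N_2$ is nonzero and centered, then $f_pzf_p$ is nonzero and orthogonal to $N_1$.

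So let $v$ be exceptional, as witnessed by $p$ and $q$, and say that $i(p) = 1$. By Lemma 3.1, some $y \in f_pN_1$ links $\psi_{p,v}$ to $\psi$. If $z$ were a nonzero centered element of the centralizer of $\psi_2$, then $yzy^*$ would be a nonzero element of the centralizer of $\psi_{p,v}$ orthogonal to $N_1$. Thus $\psi_2$ is ergodic. The last sentence of Lemma 3.1 now forces $i(q) = 2$. By symmetry $\psi_1$ is ergodic, and then so is $\psi$, by the same lemma.

Since $w_py$ links $\varphi_v$ to $\psi$, these two states are unitarily conjugate. By Lemma 3.2(b), $v$ is therefore the only exceptional vertex. After conjugating the decomposition we may assume that $\psi = \varphi_v$.

For every neighbor $p$ of $v$, the element $w_p$ now links two functionals that come from $N_{i(p)}$. As $\psi_1$ and $\psi_2$ are ergodic, Lemma 3.1 gives $w_p \in N_{i(p)}$. If $q$ lies in the branch of $p$, the path from $p$ to $q$ has no exceptional vertex. So $i(q) = i(p)$ and $w_q = w_p(w_p^*w_q) \in N_{i(p)}$, whence $P_q \subseteq N_{i(p)}$.

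Thus each branch at $v$ lies in $N_1$ or in $N_2$. Let $B_i \subseteq N_i$ be generated by the branches that lie in $N_i$. The words in $B_1$ and $B_2$ span a dense subspace of $M$, and by freeness $E_{N_i}$ maps them into $B_i$. Hence $N_i = B_i$. $\square$

\section{Prescribed Free Product Decompositions}

All of our examples are built from a single factor.

\begin{lem}
There is a non-full, non-prime, non-injective factor $P$ with a sequence of ergodic states $\omega_k$ such that the pairs $(P,\omega_k)$ are mutually non-isomorphic.
\end{lem}

Proof: Let $(N,\chi)$ be the free Araki--Woods factor of the regular representation of $\mathbb{R}$ \cite{sh}. It is non-injective, and $\log \Delta_\chi$ has Lebesgue spectrum on the complement of the cyclic vector. Choose a rationally independent Cantor set in $[1,2]$, disjoint Cantor subsets $X_k$ of it, and continuous probability measures $\mu_k$ on $X_k$. The $X_k$ are Lebesgue null, and $X_j$ does not meet the group $G_k$ generated by $X_k$ if $j \ne k$.

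Let $\rho_k$ be the quasi-free state on the CAR algebra of $L^2(\mu_k)$ with covariance $(1+e^x)^{-1}$. Then $\log \Delta_{\rho_k}$ is the fermionic second quantization of $x \oplus (-x)$. Its spectral type is carried by $G_k$, dominates $\mu_k$, and is continuous off the cyclic vector. So $\rho_k$ is an ergodic state on an injective algebra, which must be the injective $\text{III}_1$ factor $R_\infty$ \cite{ha}.

Put $P = N \ot R_\infty$ and $\omega_k = \chi \otimes \rho_k$. These states are ergodic, and the spectral type of $\log \Delta_{\omega_k}$ dominates $\mu_j$ exactly when $j = k$. $\square$

\medskip

Fix a countable set $I$. Let $\mathcal{A}$ be the free commutative semigroup on $I$, whose elements are the nonzero finite sums $a = \sum a_ie_i$ with integers $a_i \ge 0$. Let $\sim$ be \emph{any} equivalence relation on $\mathcal{A}$. A \emph{color} is either an element of $I$ or an ordered pair $(c,d)$ with $c \sim d$ and $c \ne d$. We index distinct states $\omega_k$ from Lemma 5.1 by the colors.

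Our trees will have $P$ at every factor vertex, and an edge of color $k$ will carry the state $\omega_k$. A factor vertex will be either a \emph{marker}, with one edge of a color $i \in I$, or a \emph{connector}, with two edges of colors $(c,d)$ and $(d,c)$. The two state vertices adjacent to a connector are its \emph{ends}.

For each $c \in \mathcal{A}$ choose an index $i(c)$ with $c_{i(c)} > 0$. Let $L_i$ be the list consisting of the color $i$ twice and of every color $(c,d)$ with $i(c) = i$ once. The \emph{star} of $a$ is the multiset made of $a_i$ copies of $L_i$ for each $i$. It is additive in $a$, it determines $a$, and it contains every color of the form $(a,d)$. A state vertex has \emph{type} $a$ if the colors of its edges form the star of $a$.

We now build a rooted tree $T(a)$, starting from a root of type $a$. To each free edge of color $i$ attach a marker. To each free edge of color $(c,d)$ attach a connector whose other end is a new vertex of type $d$; this uses up one edge of color $(d,c)$ at the new vertex. Repeat at all the new vertices.

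The resulting tree is reduced. The branch $B_k$ that grows from an edge of color $k$ at the root depends only on $k$. Hence $T(a+b)$ is obtained by gluing $T(a)$ and $T(b)$ at their roots. Say that a connector is \emph{matched} at an end $x$ if its edge at $x$ has a color $(c,d)$ where $c$ is the type of $x$. By construction,
\begin{equation}\label{far}
\text{every connector of $T(a)$ is matched at its end farther from the root.}
\end{equation}
Isomorphisms in the next lemma preserve colors, and hence types, but need not preserve roots.

\begin{lem}
\begin{enumerate}
\item[(a)] Let $x$ be a vertex of type $d$ in $T(a)$ such that every connector between the root and $x$ is matched at both ends. Then $d \sim a$, and $T(a)$ with its root moved to $x$ is the rooted tree $T(d)$.
\item[(b)] $T(a) \simeq T(b)$ if and only if $a \sim b$.
\item[(c)] Suppose that $T(a)$ is cut at a state vertex into $n \ge 2$ trees $T_j \simeq T(b_j)$. Then there are $d_j \sim b_j$ with $d_1+\dots+d_n \sim a$.
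\end{enumerate}
\end{lem}

Proof: (a) By induction we may assume that $x$ is joined to the root by one connector. Its colors are then $(a,d)$ and $(d,a)$, so $d \sim a$. The branches at $x$ leading away from the root are the $B_k$ for $k$ in the star of $d$, with one copy of $(d,a)$ omitted. The remaining branch consists of the connector and a vertex carrying the $B_k$ for $k$ in the star of $a$, with one copy of $(a,d)$ omitted. This is precisely $B_{(d,a)}$.

(b) If $a \sim b$ and $a \ne b$, the root of $T(a)$ has an edge of color $(a,b)$, and (a) applies. Conversely, let $x \in T(a)$ correspond to the root of $T(b)$. By \eqref{far}, applied to both roots, the connectors between them are matched at both ends. So $b \sim a$ by (a).

(c) Let the cut be at $x$, of type $d$. In $T_j$ the vertex $x$ must again have a type $d_j$. Counting markers gives $d = \sum d_j$, and so $d_j \ne d$.

Suppose that $x$ is not the root. Let $T_1$ be the piece containing the root, and let $r \in T_1$ correspond to the root of $T(b_1)$. The last connector on the path from the root to $x$ is matched at $x$ in $T(a)$. As $d_1 \ne d$, it is not matched at $x$ in $T_1$. By \eqref{far} for $T_1$, the vertex $r$ lies on the same side of this connector as $x$. Applying \eqref{far} for $T_1$ again, every connector on the path is matched at its end nearer the root of $T(a)$. These ends have the same types in $T_1$ as in $T(a)$. So the hypothesis of (a) holds.

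In all cases, then, $d \sim a$ and the branches at $x$ are the trees $B_k$. It follows that $T_j = T(d_j)$, and $d_j \sim b_j$ by (b). $\square$

\begin{thm}
Let $\sim$ be any equivalence relation on the free commutative semigroup $\mathcal{A}$ on a countable set. There are full $\text{III}_1$ factors $M_a$ with ergodic states $\varphi_a$, for $a \in \mathcal{A}$, with the following properties.
\begin{enumerate}
\item[(a)] $(M_{a+b},\varphi_{a+b}) \simeq (M_a,\varphi_a) * (M_b,\varphi_b)$.
\item[(b)] $M_a \simeq M_b$ if and only if $a \sim b$.
\item[(c)] For $n \ge 2$, $M_a$ is isomorphic to a reduced free product of $M_{b_1},\dots,M_{b_n}$ with respect to some states if and only if there are $d_j \sim b_j$ with $d_1+\dots+d_n \sim a$.
\end{enumerate}
\end{thm}

Proof: Let $M_a$ be the tree product of $T(a)$, and let $\varphi_a$ be the state at the root. It is ergodic by Lemma 3.2(d), so $M_a$ is a $\text{III}_1$ factor. As a free product of diffuse algebras, $M_a$ is full \cite{ue}. Property (a) follows from the gluing of trees. By Theorem 4.1 and Lemma 5.1, two reduced trees colored by the $\omega_k$ have isomorphic tree products exactly when they are isomorphic as colored trees. So (b) follows from Lemma 5.2(b).

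One direction of (c) follows from (a) and (b). For the other, Theorem 4.2 shows that the free factors are the tree products of the pieces $T_j$ obtained by cutting $T(a)$ at a state vertex $x$.

No piece consists of a single branch at $x$. A single marker would give $P$, which is not full. If the branch begins with a connector, deleting $x$ leaves a reduced tree with the same tree product. In it some factor vertex has just one edge, whose color is not in $I$, and no $T(b)$ has such a vertex.

Thus each $T_j$ is reduced, and so $T_j \simeq T(b_j)$. Now apply Lemma 5.2(c). $\square$

\begin{cor}
For every countable commutative semigroup $S$ there are pairwise non-isomorphic full $\text{III}_1$ factors $M_s$, $s \in S$, such that $M_s$ is a reduced free product of $M_{t_1},\dots,M_{t_n}$ with respect to some states if and only if $s = t_1+\dots+t_n$.
\end{cor}

Proof: Take $I = S$, let $a \sim b$ when $a$ and $b$ have the same image under the natural homomorphism $\mathcal{A} \to S$, and put $M_s = M_{e_s}$. $\square$

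\begin{cor}
\begin{enumerate}
\item[(a)] For every equivalence relation $\sim$ on the positive integers there is a full $\text{III}_1$ factor $M$ with a state $\varphi$ such that the free powers $(M,\varphi)^{*m}$ and $(M,\varphi)^{*n}$ are isomorphic as factors if and only if $m \sim n$.
\item[(b)] For every set $X \subseteq \{2,3,\dots\}$ there is a full $\text{III}_1$ factor which is a free product of $n \ge 2$ copies of itself, with respect to some states, if and only if $n \in X$.
\end{enumerate}
\end{cor}

Proof: For (a), let $I$ be a point. For (b), take $I = \{0\} \cup X$, and let the only possibly nontrivial class of $\sim$ be $C = \{e_0\} \cup \{e_n, ne_n : n \in X\}$. A sum of $m \ge 2$ elements of $C$ lies in $C$ only if $m \in X$ and every term is $e_m$. So $M_{e_0}$ has the required property. $\square$

\medskip

Note that for $S = \mathbb{Z}/2\mathbb{Z}$, Corollary 5.4 gives a factor $M_1$ which is a free product of three copies of itself but not of two. Moreover $M_0 \simeq M_1 * M_1$ and $M_1 \simeq M_0 * M_1$ for suitable states, so these non-isomorphic factors are free factors of one another. The change of state is essential to the construction, and we do not know whether either phenomenon occurs for tracial free products of $\text{II}_1$ factors.

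\end{document}
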